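\documentclass[11pt]{article}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\sd}{\mathbin{\triangle}}

\begin{document}

\title{Dependent Rounding for Matroid Polytopes\\ with Two-Sided Concentration}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how to round a point $x$ in a matroid polytope to a random independent set $R$ with marginals $x$. For swap rounding and pipage rounding, a monotone submodular function $f(R)$ is known to be unlikely to fall far below the multilinear value $F(x)$, but it need not be concentrated. We analyze a different procedure, \emph{polar rounding}, which runs the greedy algorithm on weights drawn from an explicit log-concave density. It works for every matroid, runs in expected polynomial time, preserves the marginals exactly, and satisfies $\E[f(R)]\ge F(x)$. In addition it has the following properties.
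\begin{itemize}
\item Monotone submodular and fractionally subadditive functions obey both Chernoff bounds around their true expectation, with the constants of independent rounding.
\item The output satisfies weak negative regression: conditioning on the presence of an element makes the rest of the set stochastically smaller.
\item The output satisfies Talagrand's convex distance inequality, and nonnegative submodular functions have dimension-free bounds on both tails even if they are not monotone.
\end{itemize}
\end{abstract}

\section{Introduction}

Independent randomized rounding \cite{RT87} owes much of its usefulness to concentration of measure. Linear functions of the rounded solution stay close to their expectations, and so do submodular functions and many other quantities. Once the solution has to satisfy a hard constraint, the variables must be rounded in a dependent way, and each of these properties has to be established again. This paper asks how many of them can be kept, by a single procedure, when the constraint is a matroid.

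\medskip\noindent
\textbf{Background:}
The two standard procedures are pipage rounding \cite{AS04,S01,CCPV11} and the swap rounding of Chekuri, Vondr\'ak and Zenklusen \cite{CVZ09}. Both turn a point $x$ into an independent set $R$ with marginals $x$, and both satisfy $\E[f(R)]\ge F(x)$ for every submodular $f$ with multilinear extension $F$. Chekuri et al.\ proved that both are negatively correlated. Their main tail estimate \cite[Theorem 1.4]{CVZ09} concerns a nonnegative monotone submodular $f$ with marginal values in $[0,1]$, and states that under swap rounding
\begin{equation}\label{eq:old}
\Pr[f(R)\le(1-\delta)F(x)]\le e^{-F(x)\delta^2/8}.
\end{equation}
Harvey and Olver \cite{HO14} replaced $8$ by $2$ and covered pipage rounding as well. Lower-tail bounds for intersections of matroids were obtained recently in \cite{AAMPZ26}.

These estimates are one-sided, and they refer to $F(x)$, which may be smaller than $\E[f(R)]$ by a constant factor. Under independent rounding, in contrast, $f$ satisfies both Chernoff bounds around its expectation \cite[Theorem 1.3]{CVZ09}; see also \cite{BLM00,V10}. Chekuri et al.\ point out this difference and note that they have no upper-tail bound.

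A second line of work looks for stronger forms of negative dependence. Qiu and Singla \cite{QS22} introduced \emph{weak negative regression} and showed that it implies $\E[f(R)]\ge F(x)$. Duppala et al.\ \cite{DLLSV23} showed that it implies the Harvey--Olver bound, and asked whether pipage and swap rounding have it. Peres, Singh and Vishnoi \cite{PSV17} proposed a rounding for all matroids with the still stronger property of negative association, but a gap was found in the proof (see \cite{QS22,DLLSV23}). To our knowledge, it has remained open whether every point of a matroid polytope has a rounding with weak negative regression.

Concentration around the mean is available for other distributions on bases. Pemantle and Peres \cite{PP14} proved it for Lipschitz functions of strongly Rayleigh measures. Maximum entropy distributions on the bases of any matroid satisfy entropy inequalities that lead to concentration \cite{CGM19,E26}. However, two elements $i,j$ can be positively correlated under a maximum entropy distribution \cite{SW75}, and then $\E[f(R)]<F(x)$ for $f(S)=\min\{1,|S\cap\{i,j\}|\}$. So for general matroids, one family of methods preserves submodular value and another gives concentration.

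\subsection{Our work}

We show that one procedure can do both. For $x$ in the base polytope, \emph{polar rounding} draws a weight vector $\theta$ with density proportional to
\[
\exp\Big(\langle\theta,x\rangle-\max_{B\text{ base}}\ \sum_{i\in B}\theta_i\Big)
\]
and returns the base of maximum weight. Section~\ref{sec:polar} gives the precise definition for all $x\in P(\cM)$. The procedure does not look at any objective function. For rational $x$ and a matroid given by an independence oracle, its output can be sampled exactly in expected polynomial time.

We begin with negative dependence. Part (ii) below is weak negative regression, in a slightly stronger form.

\begin{theorem}\label{thm:neg}
Let $\cM$ be a matroid, and let $R$ be the independent set obtained from $x\in P(\cM)$ by polar rounding.
\begin{enumerate}
\item[(i)] $\Pr[i\in R]=x_i$ for every element $i$.
\item[(ii)] If $0<x_i<1$, there is a coupling $(R^+,R^-)$ of the law of $R$ given $i\in R$ and the law of $R$ given $i\notin R$, such that $R^+\setminus\{i\}\subseteq R^-$ and $|R^-\setminus R^+|\le1$.
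\item[(iii)] $\E[f(R)]\ge F(x)$ for every submodular $f$. In particular, for every set $T$ we have $\Pr[T\subseteq R]\le\prod_{i\in T}x_i$ and $\Pr[T\cap R=\emptyset]\le\prod_{i\in T}(1-x_i)$.
\end{enumerate}
\end{theorem}

Our main result is that the Chernoff bounds for independent rounding hold without any loss.

\begin{theorem}\label{thm:main}
Let $R$ be obtained from $x\in P(\cM)$ by polar rounding. Let $f$ be a nonnegative monotone submodular function with marginal values in $[0,1]$, or a maximum of linear functions with coefficients in $[0,1]$. Then for every $\lambda\in\RR$,
\begin{equation}\label{eq:mgf}
\E[e^{\lambda f(R)}]\le e^{(e^\lambda-1)\E[f(R)]}.
\end{equation}
Consequently:
\begin{itemize}
\item If $\delta\ge0$ and $\mu\ge\E[f(R)]$, then $\Pr[f(R)\ge(1+\delta)\mu]\le\Big(\frac{e^\delta}{(1+\delta)^{1+\delta}}\Big)^\mu$.
\item If $\delta\in[0,1)$ and $0\le\mu\le\E[f(R)]$, then $\Pr[f(R)\le(1-\delta)\mu]\le\Big(\frac{e^{-\delta}}{(1-\delta)^{1-\delta}}\Big)^\mu\le e^{-\mu\delta^2/2}$.
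\end{itemize}
\end{theorem}

For submodular $f$ we may take $\mu=F(x)$ in the lower tail, which gives (\ref{eq:old}) with the constant of \cite{HO14}. Taking $\mu=\E[f(R)]$ gives a stronger lower tail together with the upper tail.

No rounding that preserves marginals has a better bound than (\ref{eq:mgf}) in terms of the expectation alone. Consider the uniform matroid of rank $d$ on $d^2$ elements with $x_i=1/d$, and let $f(S)=|S\cap A|$, where $|A|=\mu d$. Every such $A$ gives $\E[f(R)]=\mu$. For a uniformly random $A$, the law of $f(R)$ tends to Poisson as $d\to\infty$, and the Poisson law attains equality in (\ref{eq:mgf}).

Theorem~\ref{thm:main} is false for swap rounding with arbitrary exchanges, which is the setting of (\ref{eq:old}). In the uniform matroid of rank $m+1$, where $m\ge2$, merge the disjoint bases $\{a_0,\dots,a_m\}$ and $\{b_0,\dots,b_m\}$ with equal coefficients. First exchange $a_0$ with $b_0$. If $a_0$ survives, exchange $a_\ell$ with $b_\ell$ for $\ell=1,\dots,m$. Otherwise exchange $a_\ell$ with $b_{\ell+1}$, where $b_{m+1}=b_1$. Let $f(S)$ count the pairs $\{a_\ell,b_\ell\}$, $\ell\ge1$, that meet $S$. Then $\E[f(R)]=7m/8$, but $f(R)=m$ with probability at least $1/2$.

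Our method applies to a wider class of functions. We call numbers $c_i(S)\ge0$ \emph{certificates} for $f:2^N\to\RR$ if
\begin{equation}\label{eq:cert}
f(T)\ge f(S)-\sum_{i\in S\sd T}c_i(S)\qquad\text{for all }S,T\subseteq N.
\end{equation}

\begin{theorem}\label{thm:cert}
Let $R$ be obtained by polar rounding, let $f$ have certificates $c_i(S)$, and put $v(S)=\sum_ic_i(S)^2$ and $\mu=\E[f(R)]$. Then for all $\lambda\ge0$,
\[
\E[e^{\lambda f(R)-\lambda^2v(R)}]\le e^{\lambda\mu}
\qquad\text{and}\qquad
\E[e^{-\lambda f(R)}]\le e^{-\lambda\mu+\lambda^2\E[v(R)]}.
\]
In particular, if $v\le\sigma^2$, then each of $\Pr[f(R)\ge\mu+t]$ and $\Pr[f(R)\le\mu-t]$ is at most $e^{-t^2/4\sigma^2}$ for $t\ge0$.
\end{theorem}

We note two limitations. The running time of our sampler is a polynomial of high degree, so swap rounding remains the faster method. Also, we do not prove negative association.

\medskip\noindent
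\textbf{Techniques:}
The distribution we use is known in other fields. The probabilities of the bases are the Wachspress coordinates of $x$ \cite{W96}, expressed through the polar body as in \cite{JSWD05}, so Theorem~\ref{thm:neg}(i) is classical. The normalizing constant is a form of Panzer's Hepp bound \cite{P19}, and Borinsky \cite{B20} samples from such densities to evaluate Feynman integrals. Our starting inequality, Lemma~\ref{lem:prekopa}, is the consequence of Pr\'ekopa's theorem used in the theory of moment measures \cite{CK15}. It belongs to the infimal convolution method of \cite{M91,BL00}. For product measures, inequalities like those of Theorem~\ref{thm:cert} are known \cite{Sa00}.

The new part is the link with matroid exchange. Raising a single weight changes the heaviest base by one swap, and the probability of lying above the swapping threshold does not depend on the other weights. This gives Theorem~\ref{thm:neg}. Moreover, the amounts by which the chosen elements exceed their thresholds are independent exponential variables. This fact, and a variant of it for the lower tail, turn Lemma~\ref{lem:prekopa} into the sharp bound (\ref{eq:mgf}).

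\medskip\noindent
\textbf{Applications:}
We give two consequences of Theorem~\ref{thm:cert}.

\medskip\noindent
\emph{The convex distance inequality.}
Talagrand's inequality \cite{T95} holds for polar rounding in every matroid, with $8$ in place of his constant $4$. Adamczak and Polaczyk \cite{AP21} proved such an inequality for independent Bernoulli variables conditioned on their sum, which corresponds to uniform matroids.

\medskip\noindent
\emph{Non-monotone submodular functions.}
Under polar rounding, (\ref{eq:old}) holds for every nonnegative submodular function with marginal values in $[-1,1]$. It also holds with $\E[f(R)]$ in place of $F(x)$, and there is a corresponding upper-tail bound.

\medskip\noindent
\textbf{Organization:}
Section~\ref{sec:prelim} collects standard facts. Section~\ref{sec:polar} defines polar rounding, and Section~\ref{sec:neg} proves Theorem~\ref{thm:neg}. The applications are in Sections~\ref{sec:tal} and~\ref{sec:nonmon}. Appendix~\ref{app:sample} describes the exact sampler. Appendices~\ref{app:upper} and~\ref{app:lower} prove the upper and lower tails of Theorems~\ref{thm:main} and~\ref{thm:cert}.

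\section{Preliminaries}\label{sec:prelim}

We write $\theta(S)=\sum_{i\in S}\theta_i$ and $t_+=\max\{t,0\}$, and abbreviate $(S\setminus\{i\})\cup\{j\}$ to $S-i+j$. The matroid facts below can be found in \cite{Sch03}.

\paragraph{Matroid polytopes.}
Let $\cM=(N,\cI)$ have rank function $r$, rank $d$, and set of bases $\cB$, and let $n=|N|$. The convex hull of the independent sets is $P(\cM)=\{x\ge0: x(S)\le r(S)\ \forall S\}$. The convex hull of the bases is its face $B(\cM)$ given by $x(N)=d$. A set $T$ is \emph{tight} for $x\in B(\cM)$ if $x(T)=r(T)$. In that case $x$ lies in the base polytope of $(\cM|T)\oplus(\cM/T)$, and all bases of this direct sum are bases of $\cM$.

\paragraph{Matroid exchange properties.}
We use two theorems of Brualdi.

\begin{theorem}\label{thm:exch}
Let $B,B'\in\cB$.
\begin{enumerate}
\item[(a)] For each $i\in B\setminus B'$, some $j\in B'\setminus B$ makes both $B-i+j$ and $B'-j+i$ bases.
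\item[(b)] There is a bijection $\pi:B\setminus B'\to B'\setminus B$ with $B-i+\pi(i)\in\cB$ for all $i\in B\setminus B'$.
\end{enumerate}
\end{theorem}

\paragraph{Submodular functions.}
A function $f$ is submodular if the marginal value $f(S+i)-f(S)$ is non-increasing in $S\subseteq N-i$. Its multilinear extension $F(x)$ is the expectation of $f$ on a set that contains each $i$ independently with probability $x_i$.

We need only one property of the functions in Theorem~\ref{thm:main}. For every $S$ there are numbers $a_i(S)\in[0,1]$, $i\in S$, such that
\begin{equation}\label{eq:xos}
\sum_{i\in S}a_i(S)\le f(S)\qquad\text{and}\qquad f(T)\ge f(S)-\sum_{i\in S\setminus T}a_i(S)\quad\text{for all }T.
\end{equation}
For a maximum of linear functions (a fractionally subadditive function), take the coefficients of one that attains the maximum at $S$. For a monotone submodular function, add the elements of $S$ one at a time, and let $a_i(S)$ be the increment due to $i$. These increments sum to $f(S)-f(\emptyset)$, and $f(T)\ge f(S\cap T)\ge f(\emptyset)+\sum_{i\in S\cap T}a_i(S)$.

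\paragraph{Log-concavity.}
Pr\'ekopa's theorem \cite{Pr73} states that if $H:\RR\times\RR^k\to\RR$ is convex and the integrals are finite, then $t\mapsto\log\int e^{-H(t,\theta)}\,d\theta$ is concave.

\section{Polar rounding}\label{sec:polar}

We first bring the instance into a normal form. Given $x\in P(\cM)$ with $d\ge1$, add $d$ free dummy elements, truncate the matroid to rank $d$, and give each dummy the value $1-x(N)/d$. The new point is in the base polytope: write $x$ as a convex combination of independent sets, and complete each one with a uniformly random set of dummies. This padding is taken from \cite{CVZ09}.

Next, split the matroid along a nonempty proper tight set, and continue in each summand for as long as possible. A summand with a single element $i$ has $x_i\in\{0,1\}$. We fix that element to its value and remove it. What remains is a direct sum with blocks $N_1,\dots,N_q$, each with at least two elements, such that
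\begin{equation}\label{eq:reduced}
x(N_\ell)=r(N_\ell),\qquad x(S)<r(S)\quad\text{for }\emptyset\ne S\subsetneq N_\ell.
\end{equation}
We call such an instance \emph{reduced}. Applying (\ref{eq:reduced}) to $\{i\}$ and $N_\ell-i$ shows that $0<x_i<1$. Hence there are no loops or coloops, and every block meets both $B$ and its complement for every base $B$.

A base of the reduced instance gives an independent set of the original matroid, once we add the elements fixed to $1$ and discard the dummies. Properties (\ref{eq:cert}) and (\ref{eq:xos}) pass to the reduced instance, with zero coefficients on the dummies, and $v$ does not increase. The conclusions of Theorems~\ref{thm:neg}(i)--(ii), \ref{thm:main} and~\ref{thm:cert} pass back. In proving them, we therefore assume that $(\cM,x)$ is reduced and nonempty.

Define
\[
h(\theta)=\max_{B\in\cB}\theta(B)-\langle\theta,x\rangle .
\]
Adding a constant to all weights in one block changes neither $h$ nor any difference $\theta(B)-\theta(B')$. We thus regard $\theta$ as a point of $\Theta=\RR^N/\operatorname{span}\{\one_{N_1},\dots,\one_{N_q}\}$. To obtain coordinates on $\Theta$, we choose a \emph{root} in each block and set its weight to $0$. Different choices are related by an invertible linear map, so each calculation may use whichever roots are convenient.

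The greedy base meets each level set $S_{\ell,t}=\{i\in N_\ell:\theta_i>t\}$ in $r(S_{\ell,t})$ elements. If $\gamma>0$ is the least slack of the strict inequalities in (\ref{eq:reduced}), it follows that
\begin{equation}\label{eq:coercive}
h(\theta)=\sum_\ell\int_{-\infty}^\infty\big(r(S_{\ell,t})-x(S_{\ell,t})\big)\,dt\ \ge\ \gamma\sum_\ell\Big(\max_{i\in N_\ell}\theta_i-\min_{i\in N_\ell}\theta_i\Big).
\end{equation}
So $Z=\int_\Theta e^{-h}$ is finite, and the following procedure is well defined.

\begin{center}
\fbox{\begin{minipage}{0.8\linewidth}
\emph{Algorithm} \textbf{PolarRound}$(\cM,x)$:\\
\hspace*{1em}Pass to a reduced instance;\\
\hspace*{1em}Draw $\theta\in\Theta$ with density $e^{-h(\theta)}/Z$;\\
\hspace*{1em}Let $R=R(\theta)$ be the base of maximum weight;\\
\hspace*{1em}Add the elements fixed to $1$, discard the dummies, and output the result.
\end{minipage}}
\end{center}

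Outside finitely many hyperplanes, distinct bases have distinct weights, and we ignore this null set. Since $h$ is positively homogeneous and $R(\theta)$ depends only on the direction of $\theta$, we could equally draw $\theta$ uniformly from $K=\{\theta:h(\theta)\le1\}$. This is the polar body of $B(\cM)-x$, which explains the name.

The procedure is self-dual. If we replace $\cM$, $x$ and $\theta$ by the dual matroid, $\one-x$ and $-\theta$, then the instance stays reduced, $h$ is unchanged, and $R$ is replaced by $N\setminus R$.

\section{Negative dependence for polar rounding}\label{sec:neg}

Theorem~\ref{thm:neg} comes from the conditional law of a single weight. Fix an element $i$, choose roots different from $i$, and let $\theta_{-i}$ denote the other weights. Let $B^+$ be the heaviest base containing $i$, and let $B^-$ be the heaviest base avoiding $i$. Both are determined by $\theta_{-i}$.

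\begin{lemma}\label{lem:one}
Given $\theta_{-i}$, the base $R$ equals $B^+$ with probability $x_i$, and equals $B^-$ otherwise. Moreover, $B^-=B^+-i+j$ for some $j$.
\end{lemma}

\begin{proof}
Put $t=\theta(B^+)-\theta(B^-)$, which is $\theta_i$ plus a function of $\theta_{-i}$. Then $R=B^+$ for $t>0$, and $R=B^-$ for $t<0$. Up to a term depending only on $\theta_{-i}$, we have $h=t_+-x_it$. The two cases therefore have probabilities proportional to
\[
\int_0^\infty e^{-(1-x_i)t}\,dt=\frac1{1-x_i}\qquad\text{and}\qquad\int_{-\infty}^0e^{x_it}\,dt=\frac1{x_i}.
\]
After normalization these are $x_i$ and $1-x_i$.

By Theorem~\ref{thm:exch}(a), there is a $j$ such that $B^+-i+j$ and $B^--j+i$ are bases. The first avoids $i$, so its weight is at most $\theta(B^-)$. The second contains $i$, so its weight is at most $\theta(B^+)$. Their weights sum to $\theta(B^+)+\theta(B^-)$, so both inequalities are equalities. Hence $B^+-i+j=B^-$.
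\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:neg}]
By Lemma~\ref{lem:one}, the event $i\in R$ has probability $x_i$ and is independent of $\theta_{-i}$. So $B^+$ has the law of $R$ given $i\in R$, and $B^-$ has the law of $R$ given $i\notin R$. This proves (i) and (ii).

Part (iii) follows from (ii), in the original instance, by the argument of \cite{QS22}. Let $X$ be the indicator vector of $R$. Let $\hat X$ be independent of $X$ and have independent $0/1$ coordinates with means $x_i$. Put $Y^i=(\hat X_1,\dots,\hat X_i,X_{i+1},\dots,X_n)$, and let $D_i$ be the marginal value of $i$ with respect to the other coordinates of $Y^i$. Then
\[
\E[f(Y^{i-1})]-\E[f(Y^i)]=\E[(X_i-x_i)D_i].
\]
This is zero if $x_i\in\{0,1\}$. Otherwise it equals $x_i(1-x_i)\big(\E[D_i\mid X_i=1]-\E[D_i\mid X_i=0]\big)$, which is nonnegative by (ii), because $D_i$ is non-increasing in $X_{i+1},\dots,X_n$. Summing over $i$ gives $\E[f(R)]\ge F(x)$. The last two inequalities in (iii) are the cases $f=-\prod_{i\in T}X_i$ and $f=-\prod_{i\in T}(1-X_i)$.
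\end{proof}

\section{The convex distance inequality}\label{sec:tal}

The convex distance from a set $S$ to a nonempty family $\cA\subseteq2^N$ is
\[
d_{\rm c}(S,\cA)=\max_{c\ge0,\ \|c\|_2\le1}\ \min_{A\in\cA}\ c(S\sd A).
\]

\begin{corollary}
If $R$ is obtained by polar rounding, then for all $\cA$ and $t\ge0$,
\[
\Pr[R\in\cA]\cdot\Pr[d_{\rm c}(R,\cA)\ge t]\le e^{-t^2/8}.
\]
\end{corollary}

\begin{proof}
Let $f(S)=d_{\rm c}(S,\cA)$, and let $c$ attain the maximum for $S$. For every $T$ and every $A\in\cA$ we have $c(T\sd A)\ge c(S\sd A)-c(S\sd T)$. So the maximizers are certificates, with $v\le1$. Let $\mu=\E[f(R)]$. Since $f$ vanishes on $\cA$, Theorem~\ref{thm:cert} gives $\Pr[R\in\cA]\le e^{-\mu^2/4}$. It also gives $\Pr[f(R)\ge t]\le e^{-(t-\mu)_+^2/4}$. Finally, $\mu^2+(t-\mu)_+^2\ge t^2/2$.
\end{proof}

\section{Non-monotone submodular functions}\label{sec:nonmon}

Under independent rounding, Vondr\'ak \cite{V10} derived concentration for non-monotone functions from a self-bounding property with constant $2$. We use a version of that property for certificates.

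\begin{corollary}
Let $f\ge0$ be submodular with marginal values in $[-1,1]$. Let $R$ be obtained from $x$ by polar rounding, and let $\mu=\E[f(R)]$. For $\delta\ge0$,
\[
\Pr[f(R)\ge(1+\delta)\mu]\le e^{-\mu\delta^2/(8+8\delta)}.
\]
For $\delta\in[0,1]$ and $0\le\mu_0\le\mu$, in particular for $\mu_0=F(x)$,
\[
\Pr[f(R)\le(1-\delta)\mu_0]\le e^{-\mu_0\delta^2/8}.
\]
\end{corollary}

\begin{proof}
Fix $S$. For $A\subseteq S$ let $\bar f(A)=\min\{f(A'):A\subseteq A'\subseteq S\}$. This function is nonnegative and monotone, with marginal values at most $1$. It is submodular, as one sees by taking the union and intersection of two minimizers. Also $\bar f\le f$ and $\bar f(S)=f(S)$. So (\ref{eq:xos}), applied to $\bar f$, gives numbers $c_i\in[0,1]$, $i\in S$, with
\[
c(S)\le f(S),\qquad f(S\cap T)\ge f(S)-c(S\setminus T)\quad\text{for all }T.
\]
The same argument for the function $A\mapsto f(N\setminus A)$ and the set $N\setminus S$ gives $c_i\in[0,1]$, $i\notin S$, with
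\[
c(N\setminus S)\le f(S),\qquad f(S\cup T)\ge f(S)-c(T\setminus S)\quad\text{for all }T.
\]
By submodularity, $f(T)\ge f(S\cap T)+f(S\cup T)-f(S)\ge f(S)-c(S\sd T)$. Thus $f$ has certificates with $v\le2f$.

For $0\le\lambda\le1/4$, Theorem~\ref{thm:cert} now yields
\[
\E[e^{(\lambda-2\lambda^2)f(R)}]\le e^{\lambda\mu},\qquad \E[e^{-\lambda f(R)}]\le e^{-(\lambda-2\lambda^2)\mu}\le e^{-(\lambda-2\lambda^2)\mu_0}.
\]
Apply Markov's inequality, with $\lambda=\delta/(4+4\delta)$ in the first bound and $\lambda=\delta/4$ in the second.
\end{proof}

\appendix

\section{Exact sampling}\label{app:sample}

We combine a grid walk in the style of \cite{AK91} with the idea of G\"obel, Liu, Manurangsi and Pappik \cite{GLMP24} of removing the error of a Markov chain by a rarely executed exhaustive computation. We use three published results.
\begin{itemize}
\item For a full-dimensional polytope in $\RR^k$ with a separation oracle and inequalities of polynomial encoding length, one can in polynomial time optimize linear functions, and find a rational ellipsoid that is contained in the polytope and whose dilation by $(k+1)\sqrt k$ about its center contains it \cite{GLS88}.
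\item If $p$ is a log-concave function on a convex body $Q$ of diameter $\Delta$, and $S\subseteq Q$ has piecewise smooth boundary, then $\int_{\partial S\cap\operatorname{int}Q}p\ge\Delta^{-1}\min\{\int_Sp,\int_{Q\setminus S}p\}$ \cite{LS93}.
\item A lazy reversible Markov chain with conductance $\Phi$ and stationary law $\pi$ is within a factor $1\pm\eps$ of $\pi$ at every state after $O(\Phi^{-2}\log\frac1{\eps\pi_{\min}})$ steps \cite{SJ89}.
\end{itemize}

\begin{lemma}
Given an independence oracle and a rational $x\in P(\cM)$, the output of polar rounding can be sampled exactly, in expected time polynomial in $n$ and the encoding length of $x$.
\end{lemma}

\begin{proof}
Tight sets can be found by submodular function minimization. The blocks are independent, so we treat one block, with $\Theta=\RR^k$. We need the order of the weights at a uniform point of $K=\{h\le1\}$. This polytope is defined by the inequalities $\langle\theta,\one_B-x\rangle\le1$, and the greedy algorithm separates over them. It contains a neighborhood of $0$, and it is bounded by (\ref{eq:coercive}).

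By the first result above, with square roots approximated within a factor of $2$, we can compute a rational affine image $K'$ of $K$ that contains the unit ball and lies in $Q=[-4k^2,4k^2]^k$. The gauge $G(y)=\min\{t\ge0:y\in tK'\}$ is convex and $1$-Lipschitz, and linear programming computes it exactly at rational points.

\emph{Reduction to a finite distribution.}
Let $V=3k(G-1)_+$. Then
\[
\int_{\RR^k}2^{-V}\le\vol(K')\Big(1+\int_1^\infty kt^{k-1}e^{-2k(t-1)}\,dt\Big)\le2\vol(K').
\]
Divide $Q$ into $M=(24k^4)^k$ cubes of side $\eta=1/(3k^2)$. Give the cube with center $z$ the weight $2^{-\lfloor V(z)\rfloor}$, and let $\pi$ be the distribution proportional to these weights. On each cube, $V$ is within $1/2$ of $V(z)$. So the weight is within a factor of $3$ of $2^{-V}$ throughout the cube, and every cube meeting $K'$ has weight $1$. Choose a cube from $\pi$ and a uniform point in it. This point lies in $K'$ with probability at least $1/6$, and conditioned on that event it is uniform in $K'$. We repeat until the event occurs.

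\emph{Sampling from $\pi$.}
Run the lazy Metropolis walk on the grid of cubes. Adjacent weights differ by a factor of at most $2$, so each move to a neighbor has probability at least $1/(8k)$. The second result above, with $p=2^{-V}$ and $S$ a union of cubes, shows that the conductance is $\Omega(\eta/(k\operatorname{diam}Q))=1/\mathrm{poly}(k)$. Also $\pi_{\min}\ge2^{-\mathrm{poly}(k)}$. Let $\eps=M^{-3}$. After $T=\mathrm{poly}(k)$ steps from a fixed cube, the law $p_T$ of the walk satisfies $p_T\le(1+\eps)\pi$. Hence $p'=(\pi-(1-\eps)p_T)/\eps$ is a probability vector.

With probability $1-\eps$ we output the endpoint of the walk. With probability $\eps$ we compute $\pi$, $p_T$ and $p'$ in rational arithmetic and sample from $p'$, which takes at most $M^3$ times a polynomial number of steps. The result has law exactly $\pi$, and the expected time is polynomial.

\emph{The point in the cube.}
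We reveal its binary digits one position at a time, until they determine both membership in $K'$ (through the Lipschitz bound on $G$) and the order of the weights. After $t$ positions this can fail only if the point is within $\mathrm{poly}(k)2^{-t}$ of $\partial K'$ or of the image of a hyperplane $\theta_i=\theta_j$. That event has probability at most $2^{\mathrm{poly}(k)-t}$, so this stage also takes expected polynomial time.
\end{proof}

\section{Upper-tail estimates under polar rounding}\label{app:upper}

Here we prove (\ref{eq:mgf}) for $\lambda\ge0$, and the first inequality of Theorem~\ref{thm:cert}. The idea is to charge each base a penalty and see how the normalizing constant responds. For $u:\cB\to\RR$, define
\[
h_u(\theta)=\max_{B\in\cB}\big(\theta(B)-u(B)\big)-\langle\theta,x\rangle,\qquad Z_u=\int_\Theta e^{-h_u}.
\]
The first lemma uses only convexity; compare \cite{CK15}.

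\begin{lemma}\label{lem:prekopa}
For every $u:\cB\to\RR$,
\[
\E\Big[\exp\Big(\min_{B\in\cB}\{u(B)+\theta(R)-\theta(B)\}\Big)\Big]=\frac{Z_u}{Z}\le e^{\E[u(R)]}.
\]
\end{lemma}

\begin{proof}
The minimum equals $h(\theta)-h_u(\theta)$, which gives the identity. The function $h_{tu}(\theta)$ is a maximum of linear functions of $(t,\theta)$, so $L(t)=\log Z_{tu}$ is concave by Pr\'ekopa's theorem. We have $|h_{tu}-h|\le|t|\max_B|u(B)|$ everywhere. For almost every $\theta$, we also have $h_{tu}(\theta)=h(\theta)-tu(R(\theta))$ once $|t|$ is small enough. Dominated convergence gives $L'(0)=\E[u(R)]$, and concavity gives $L(1)-L(0)\le L'(0)$.
\end{proof}

To use the lemma, we need a lower bound on $\theta(R)-\theta(B)$. Define the \emph{gaps} of the elements $i\in R$ and $j\notin R$ by
\begin{align*}
g_i&=\theta_i-\max\{\theta_{j'}:j'\notin R,\ R-i+j'\in\cB\},\\
g_j&=\min\{\theta_{i'}:i'\in R,\ R-i'+j\in\cB\}-\theta_j.
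\end{align*}
They are finite because there are no loops or coloops. Theorem~\ref{thm:exch}(b) writes $\theta(R)-\theta(B)$ as the sum of $\theta_i-\theta_{\pi(i)}$ over $i\in R\setminus B$. Hence, for every base $B$,
\begin{equation}\label{eq:gaps}
\theta(R)-\theta(B)\ge\sum_{i\in R\setminus B}g_i\qquad\text{and}\qquad\theta(R)-\theta(B)\ge\sum_{j\in B\setminus R}g_j.
\end{equation}

\begin{lemma}\label{lem:gaps}
Given $R$, the gaps $g_i$, $i\in R$, are independent exponential variables with rates $1-x_i$. Given $R$, each gap $g_j$, $j\notin R$, is exponential with rate $x_j$.
\end{lemma}

\begin{proof}
Fix a base $B$, choose the roots outside $B$, and condition on the weights outside $B$. This fixes $\tau_i=\max\{\theta_j:j\notin B,\ B-i+j\in\cB\}$ for each $i\in B$. By Theorem~\ref{thm:exch}(b), we have $R=B$ if and only if $\theta_i>\tau_i$ for all $i\in B$. On this orthant, the density of $(\theta_i)_{i\in B}$ is proportional to $\prod_{i\in B}e^{-(1-x_i)\theta_i}$. So the variables $g_i=\theta_i-\tau_i$ have the stated joint law, whatever the weights outside $B$ are. The second statement follows by duality.
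\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, upper tail]
Let $\lambda\ge0$ and $s=e^\lambda-1$, and write $a_i=a_i(R)$. By (\ref{eq:xos}) and (\ref{eq:gaps}), every base $B$ satisfies
\begin{align*}
sf(B)+\theta(R)-\theta(B)&\ge sf(R)+\sum_{i\in R\setminus B}(g_i-sa_i)\\
&\ge s\Big(f(R)-\sum_{i\in R}a_i\Big)+\sum_{i\in R}\min\{sa_i,g_i\}.
\end{align*}
Call the last expression $W$. It does not depend on $B$, so Lemma~\ref{lem:prekopa} with $u=sf$ gives $\E[e^W]\le e^{s\E[f(R)]}$.

If $g$ is exponential with rate at most $1$ and $b\ge0$, then
\[
\E[e^{\min\{b,g\}}]=1+\int_0^be^t\Pr[g>t]\,dt\ge1+b.
\]
By Lemma~\ref{lem:gaps}, it follows that
\[
\E[e^W\mid R]\ge e^{s(f(R)-\sum_ia_i)}\prod_{i\in R}(1+sa_i)\ge(1+s)^{f(R)}=e^{\lambda f(R)}.
\]
The second inequality uses $\sum_ia_i\le f(R)$, $e^s\ge1+s$, and $1+sa\ge(1+s)^a$ for $a\in[0,1]$. This proves (\ref{eq:mgf}) for $\lambda\ge0$. Markov's inequality with $e^\lambda=1+\delta$ gives the upper tail.
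\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cert}, upper tail]
Write $c_i=c_i(R)$. Averaging the two inequalities in (\ref{eq:gaps}) and using (\ref{eq:cert}), we get for every base $B$
\[
\lambda f(B)+\theta(R)-\theta(B)\ge\lambda f(R)-\sum_{i\in N}(\lambda c_i-g_i/2)_+.
\]
Given $R$, each gap has density at most $1$, so
\[
\E[(\lambda c_i-g_i/2)_+\mid R]=\int_0^{\lambda c_i}\Pr[g_i<2t\mid R]\,dt\le\lambda^2c_i^2.
\]
Apply Lemma~\ref{lem:prekopa} with $u=\lambda f$, and then Jensen's inequality conditionally on $R$. This gives $\E[e^{\lambda f(R)-\lambda^2v(R)}]\le e^{\lambda\mu}$. If $v\le\sigma^2$, the tail bound follows from Markov's inequality with $\lambda=t/(2\sigma^2)$.
\end{proof}

\section{Lower-tail estimates under polar rounding}\label{app:lower}

It remains to prove (\ref{eq:mgf}) for negative exponents, and the second inequality of Theorem~\ref{thm:cert}.

\paragraph{Notation.}
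Fix a penalty $u:\cB\to\RR$. For a base $B$ we use the following notation.
\begin{itemize}
\item $C_B$ is the set of $\theta\in\Theta$ for which $B$ maximizes $\theta(B')-u(B')$. These cells cover $\Theta$ and overlap in null sets. Each has positive measure, since it contains a neighborhood of $t\one_B$ for large $t$.
\item $m_B=\int_{C_B}e^{-h_u}$, so that $\sum_Bm_B=Z_u$.
\item $\E_B$ is expectation with respect to the density $e^{-h_u}/m_B$ on $C_B$.
\item $R=R(\theta)$ is still the heaviest base \emph{without} penalties, and $\Delta_B=\theta(R)-\theta(B)$.
\end{itemize}
For $b\ge0$ let $\phi(b)=e^{-b}-1+b$. Then $\phi(b)\le b^2/2$, and by convexity $\phi(ab)\le a\phi(b)$ for $a\in[0,1]$.

\paragraph{Proof overview.}
For the upper tail we applied (\ref{eq:xos}) at $R$. Now we need a lower bound on $f(R)$, so we must apply it at a different base. On the cell $C_B$ we use $B$. There $h=h_u+u(B)+\Delta_B$, and so for any $\psi:\cB\to\RR$, Lemma~\ref{lem:prekopa} gives
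\begin{equation}\label{eq:cells}
\E[e^{\psi(R)}]=\sum_{B\in\cB}\frac{m_B}{Z}\,\E_B[e^{\psi(R)-u(B)-\Delta_B}]\le e^{\E[u(R)]}\max_{B\in\cB}\E_B[e^{\psi(R)-u(B)-\Delta_B}].
\end{equation}
We will choose $u$ so that the maximum is at most $1$. To do so, we split $\Delta_B$ into one term for each element of $B$, and show that this term nearly pays for the loss of that element. We start with the one-dimensional estimate.

\begin{lemma}\label{lem:scalar}
For $b\ge0$, let $w_b(t)=e^{b+t}$ if $t<0$, and $w_b(t)=1$ if $t\ge0$. If $Y$ is exponential with rate $p\in(0,1]$, then $\E[w_b(a+Y)]\le e^{\phi(b)}$ for every $a\in\RR$.
\end{lemma}

\begin{proof}
Suppose first that $p=1$. For $a\ge0$ the expectation is $1$. For $a=-y<0$ it equals
\[
\int_0^ye^{b-y+t}e^{-t}\,dt+e^{-y}=e^{b-y}(y+e^{-b})\le e^{b-y}e^{y+e^{-b}-1}=e^{\phi(b)}.
\]
For $p<1$, the variable $Y$ is distributed as the sum of a geometric number (at least one) of independent exponentials of rate $1$. Condition on their number and on all but the first, and apply the case $p=1$.
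\end{proof}

\begin{lemma}\label{lem:cell}
For every penalty $u$, every base $B$, and all numbers $b_i\ge0$,
\[
\E_B\big[e^{b(B\setminus R)-\Delta_B}\big]\le\exp\Big(\sum_{i\in B}\phi(b_i)\Big),\qquad
\E_B\big[e^{b(R\setminus B)-\Delta_B}\big]\le\exp\Big(\sum_{i\notin B}\phi(b_i)\Big).
\]
\end{lemma}

\begin{proof}
The second inequality is the first one for the dual instance, in which $N\setminus B'$ receives the penalty $u(B')$. To prove the first, write $B=\{1,\dots,d\}$ and choose the roots outside $B$. For $0\le k\le d$, let
\[
U_k=\max\{\theta(B')-\theta(B):\ B'\in\cB,\ B'\supseteq\{k+1,\dots,d\}\}.
\]
Then $U_0=0$ and $U_d=\Delta_B$, and $U_k$ does not depend on $\theta_{k+1},\dots,\theta_d$.

For $k\ge1$, divide the bases in the definition of $U_k$ according to whether they contain $k$. Some base of the form $B-k+j$ does not, since $k$ is not a coloop. We obtain $U_k=\max\{U_{k-1},A_k-\theta_k\}$, where neither $U_{k-1}$ nor $A_k$ depends on $\theta_k,\dots,\theta_d$. With $t_k=A_k-U_{k-1}$, this gives
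\[
U_k-U_{k-1}=(t_k-\theta_k)_+,\qquad\Delta_B=\sum_{k=1}^d(t_k-\theta_k)_+.
\]

We claim that $k\notin R$ implies $\theta_k<t_k$. Let $B'\supseteq\{k,\dots,d\}$ attain $U_{k-1}$. By Theorem~\ref{thm:exch}(a), there is a $j\in R\setminus B'$ such that $B'-k+j$ and $R-j+k$ are bases. As $R$ is the unique heaviest base, $\theta_j>\theta_k$. So $B'-k+j$ is heavier than $B'$, and it contains $\{k+1,\dots,d\}$. Hence $U_k>U_{k-1}$, which proves the claim. It follows that
\begin{equation}\label{eq:prod}
e^{b(B\setminus R)-\Delta_B}\le\prod_{k=1}^dw_{b_k}(\theta_k-t_k).
\end{equation}

Now consider the law of $\theta_k$ under $\E_B$, given all the other weights. The cell is defined by the inequalities $\theta(B)-\theta(B')\ge u(B)-u(B')$. Those with $k\in B'$ do not involve $\theta_k$, and those with $k\notin B'$ bound it from below. On the resulting half-line, the density is proportional to $e^{-(1-x_k)\theta_k}$. So $\theta_k$ is conditionally a constant plus an exponential variable of rate $1-x_k$.

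Neither $t_k$ nor the first $k-1$ factors in (\ref{eq:prod}) depend on $\theta_k$. Lemma~\ref{lem:scalar} therefore gives
\[
\E_B\Big[\prod_{i\le k}w_{b_i}(\theta_i-t_i)\Big]\le e^{\phi(b_k)}\,\E_B\Big[\prod_{i<k}w_{b_i}(\theta_i-t_i)\Big].
\]
Applying this for $k=d,d-1,\dots,1$ proves the lemma.
\end{proof}

We can now finish both theorems.

\begin{proof}[Proof of Theorem~\ref{thm:main}, lower tail]
Let $\lambda\ge0$ and $s=1-e^{-\lambda}$, so that $\lambda-s=\phi(\lambda)$. Take $\psi=-\lambda f$ and $u=-sf$. By (\ref{eq:xos}) at the base $B$,
\[
\psi(R)-u(B)\le-\phi(\lambda)f(B)+\sum_{i\in B\setminus R}\lambda a_i(B).
\]
Lemma~\ref{lem:cell} then gives
\[
\E_B[e^{\psi(R)-u(B)-\Delta_B}]\le\exp\Big(-\phi(\lambda)f(B)+\sum_{i\in B}\phi(\lambda a_i(B))\Big)\le1,
\]
because $\sum_i\phi(\lambda a_i(B))\le\phi(\lambda)\sum_ia_i(B)\le\phi(\lambda)f(B)$. By (\ref{eq:cells}),
\[
\E[e^{-\lambda f(R)}]\le e^{(e^{-\lambda}-1)\E[f(R)]},
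\]
which completes the proof of (\ref{eq:mgf}). The right-hand side can only increase if $\E[f(R)]$ is replaced by a smaller number $\mu$. Markov's inequality with $e^{-\lambda}=1-\delta$ gives the lower tail, and its simplified form follows from $(1-\delta)\log(1-\delta)\ge-\delta+\delta^2/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cert}, lower tail]
Take $\psi=-\lambda f$ and $u=-\lambda f+\lambda^2v$. Fix a base $B$, and put $b_i=2\lambda c_i(B)$. By (\ref{eq:cert}),
\[
\psi(R)-u(B)-\Delta_B\le-\lambda^2v(B)+\tfrac12\big(b(B\setminus R)-\Delta_B\big)+\tfrac12\big(b(R\setminus B)-\Delta_B\big).
\]
The Cauchy--Schwarz inequality, Lemma~\ref{lem:cell}, and the bound $\phi(b_i)\le2\lambda^2c_i(B)^2$ give
\[
\E_B[e^{\psi(R)-u(B)-\Delta_B}]\le\exp\Big(-\lambda^2v(B)+\tfrac12\sum_{i\in N}\phi(b_i)\Big)\le1.
\]
By (\ref{eq:cells}), $\E[e^{-\lambda f(R)}]\le e^{-\lambda\mu+\lambda^2\E[v(R)]}$. If $v\le\sigma^2$, the tail bound follows with $\lambda=t/(2\sigma^2)$.
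\end{proof}

\end{document}
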